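\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[paper=a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\pe}{\mathbf{e}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fill}{Fill}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{question}[prop]{Question}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\begin{document}

\title{Dissipative real H\'enon maps are mildly dissipative}
\author{Claude}
\date{Autonomous unpublished manuscript}

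\begin{abstract}
For a real H\'enon map with Jacobian of modulus less than $1$, and any ergodic measure not carried by a sink, we show that both branches of almost every stable manifold are unbounded. In other words, the map is mildly dissipative. This answers a question of Crovisier and Pujals, who had treated Jacobians of modulus less than $1/4$. As a consequence, their closing lemma, and the solution of Tresser's conjecture on the boundary of zero entropy by Crovisier, Pujals and Tresser, extend to the whole dissipative H\'enon family. The main geometric ingredient is a John-like property, valid without hyperbolicity, which rules out thin channels along stable curves. It also shows that mild dissipation is generic among dissipative embeddings of the disk.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble on dissipative dynamics}
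Much of what is known about the real H\'enon family
$$f_{c,b}(x,y)=(x^2+c-by,\ x)$$
was obtained by perturbing the quadratic family, and requires the Jacobian $b$ to be extremely small. This is the case for the strange attractors of Benedicks and Carleson \cite{BC} and for the renormalization theory of de Carvalho, Lyubich and Martens \cite{CLM}.

Crovisier and Pujals \cite{CP} replaced this smallness condition by a topological one, now called \emph{mild dissipation}. Under this condition they reduced the dynamics to that of a map of a real tree and proved a closing lemma. With Tresser \cite{CPT} they went on to describe the mildly dissipative systems of zero entropy. They proved in particular Tresser's conjecture for this class: the systems lying at the transition to positive entropy are infinitely renormalizable.

We will see that in the H\'enon family mild dissipation follows from $\abs{b}<1$.

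\subsection{One-dimensional prototype}
Interval dynamics is tractable largely because points separate the line. For the degenerate map $f_{c,0}$ the same role is played by the vertical lines, which are collapsed to points and separate the plane. Mild dissipation asks that stable manifolds retain this feature.

Let $f$ be an area contracting diffeomorphism of $\R^2$ and $\nu$ a compactly supported ergodic probability measure. If both Lyapunov exponents of $\nu$ are negative, then $\nu$ is carried by a \emph{sink}, that is, a hyperbolic attracting cycle. Otherwise the exponents satisfy $\chi^-<0\leq\chi^+$, and $\nu$-almost every $x$ has a stable manifold $W^s(x)$, which is an injectively immersed line. The two branches of $W^s(x)\setminus\set{x}$ are the \emph{separatrices} of $x$. We say that $f$ is \emph{mildly dissipative} if for every such $\nu$, both separatrices of $\nu$-almost every point are unbounded. For an embedding of a closed disk into its interior, one requires instead that both separatrices reach the boundary.

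In \cite{CP} this is established for $f_{c,b}$ when $\abs{b}<1/4$. The proof takes place in $\C^2$ and, following \cite{DL15,LP}, applies Wiman's theorem along complex stable manifolds. In degree $d$ this method needs $\abs{\jac f}<1/d^2$. Crovisier and Pujals ask the following in \cite[\S 3.1]{list}.

\begin{question}\label{q:CP}
Is every H\'enon map $f_{c,b}$ with $0<\abs{b}<1$ mildly dissipative?
\end{question}

For maps which are uniformly hyperbolic in $\C^2$, Dujardin and Lyubich \cite[\S 4]{DL} showed, using an idea of Berger, that Wiman's theorem can be replaced by a direct estimate on the size of stable slices. This improves $1/d^2$ to $1/d$. We are not aware of any improvement of the bound without hyperbolicity.

\subsection{Main result}
We answer Question~\ref{q:CP} affirmatively, in any degree.

\begin{mainthm}
Let $f$ be a polynomial automorphism of $\R^2$ with dynamical degree $d>1$ and $\abs{\jac f}<1$. Then $f$ is mildly dissipative.
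\end{mainthm}

Most of the proof applies to smooth maps, and identifies the only possible obstruction. A separatrix of a periodic point is a \emph{connection} if it ends along a branch of the local unstable manifold of another periodic point $q$. If $q$ has a multiplier $\pm1$, this means a topologically repelling branch of its local center manifold.

\begin{thm}\label{thm:smooth}
Let $f$ be a $C^2$ diffeomorphism of $\R^2$ such that $\abs{\jac f}<1$ on a closed topological disk $D$. Let $\Lambda=f(\Lambda)$ be a compact subset of the interior of $D$.
\begin{enumerate}
\item If $\nu$ is an ergodic measure on $\Lambda$ which is not carried by a periodic orbit, then for $\nu$-almost every $x$, no separatrix of $x$ is contained in $\Lambda$.
\item If every iterate of $f$ has finitely many fixed points in $\Lambda$, then any separatrix of a periodic point which is contained in $\Lambda$ is a connection.
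\end{enumerate}
\end{thm}

\begin{cor}\label{cor:generic}
Let $2\leq r\leq\infty$. Every area contracting Kupka--Smale $C^r$ embedding of the closed disk into its interior is mildly dissipative. In particular, mild dissipation is $C^r$ generic among area contracting embeddings.
\end{cor}

The Main Theorem removes the restriction on the Jacobian from the results of \cite{CP,CPT}. Below, entropy refers to the restriction of the map to its set of bounded orbits. A map $f$ is \emph{infinitely renormalizable} if for arbitrarily large $n$ there is a closed topological disk $\Delta$ such that $f^n(\Delta)\subset\Delta$ and $\Delta,\ldots,f^{n-1}(\Delta)$ are pairwise disjoint.

\begin{cor}\label{cor:henon}
Let $f=f_{c,b}$ with $c\in\R$ and $0<\abs{b}<1$.
\begin{enumerate}
\item Every invariant probability measure is supported in the closure of the set of real periodic points.
\item If $f$ has zero entropy, then either it is infinitely renormalizable, or its periods are bounded and every bounded forward orbit converges to a periodic orbit.
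\item If $f$ has zero entropy and is a limit of H\'enon maps with positive entropy, then it is infinitely renormalizable.
\end{enumerate}
\end{cor}

Assertion (3) is Tresser's conjecture for the dissipative H\'enon family, which is recorded in \cite[\S 3.2]{list} as open in the absence of mild dissipation. Assertion (1) answers a question of \cite[\S 3.3]{list} in the dissipative case.

\subsection{Outline}
Our argument bears some resemblance to the analysis of hyperbolic maps in \cite{DL}, whose key step is a John-like property of the Julia set along the leaves. This property forbids long thin channels between components, and the topology of the components is then deduced from it. In \cite{DL} it comes from uniform hyperbolicity. We observe that in the real plane, area contraction alone yields a property of this kind along stable curves.

Assume that a continuum $Y\subset\Lambda$ comes close to a point $x$ from both sides of its local stable curve $\sigma$, without crossing it. Closing $Y$ by a short segment, we enclose a region of small area which contains one end of $\sigma$. This region must form a thin channel along $\sigma$. Under $f$ the area decreases and the channel is drawn towards $f(x)$, so we can cut it again by another short segment. Repeating this, we find that the iterates of $Y$ can never move away from those of $x$. Thus \emph{local stable curves act as barriers, although they are not yet known to separate anything} (Section~\ref{sec:channels}).

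For an aperiodic measure, a typical point is flanked by infinitely many such barriers, so no bounded separatrix can accumulate at it. The limit set of a typical bounded separatrix must then contain a periodic point. But two separatrices accumulating at the same point form a continuum going around the barriers between them, which gives a contradiction (Section~\ref{sec:aperiodic}).

For a periodic point, the channel argument shows that a bounded separatrix does not accumulate on itself. It therefore leads to a fixed prime end, and we prove that it lands there as a connection (Section~\ref{sec:periodic}). Complex analysis enters only at the last step, to exclude connections (Section~\ref{sec:polynomial} and Appendix~\ref{app:parabolic}). The corollaries are proved in Section~\ref{sec:complements}.

\subsection*{Notes}
Several ingredients are classical. Lemma~\ref{lem:fill}(iii) is a dissipative form of Mather's accumulation lemma \cite{Mather}, and closing a separatrix by a short segment is a familiar device (see e.g. \cite{Pixton}). The argument of Lemma~\ref{lem:principal} is due to Cartwright and Littlewood \cite{CL}. The relation between fixed prime ends and accessible saddles was studied in \cite{Mather,AY}. For two saddles, Proposition~\ref{prop:ushiki} is a theorem of Ushiki \cite{Ushiki}, and the curve of Appendix~\ref{app:parabolic} goes back to Ueda \cite{Ueda}.

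\section{Preliminaries and notation}

\emph{In Sections 2 to 5, $f$, $D$ and $\Lambda$ are as in Theorem~\ref{thm:smooth}.} We fix $\delta<1$ such that $\abs{\jac f}\leq\delta$ on $D$, and a Lipschitz constant $M\geq1$ for $f$ on $D$. We extend $f$ to the sphere $S^2=\R^2\cup\set{\infty}$ by fixing $\infty$.

\subsection{Filled sets}
For a compact set $E\subset\R^2$, let $\Fill(E)$ be the union of $E$ and the bounded components of its complement. This operation is monotone and idempotent, and it commutes with $f$. If $E\subset D$ then $\Fill(E)\subset D$, hence
\begin{equation}\label{eq:fill}
\area(\Fill(f(E)))\leq\delta\area(\Fill(E)).
\end{equation}
We denote by $\Lambda_r$ the closed $r$-neighborhood of $\Lambda$.

\begin{lem}\label{lem:fill}\
\begin{enumerate}[(i)]
\item A compact set whose backward orbit stays in $D$ has zero area and does not separate the plane.
\item $\area(\Fill(\Lambda_r))\to0$ as $r\to0$.
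\item Let $Y\subset\Lambda$ be a continuum and $\beta$ an arc whose backward orbit stays in $D$. If both endpoints of $\beta$ belong to $Y$, then $\beta\subset Y$.
\end{enumerate}
\end{lem}

\begin{proof}
For a set $E$ as in (i), \eqref{eq:fill} gives $\area(\Fill(E))\leq\delta^n\area(D)$ for all $n$, which proves (i). In particular every point outside $\Lambda$ can be joined to infinity by a path avoiding $\Lambda$. So the sets $\Fill(\Lambda_r)$ decrease to $\Lambda$, whence (ii). If (iii) failed, a subarc of $\beta$ would be a crosscut of the simply connected domain $S^2\setminus Y$. Its union with $Y$ would separate the plane, contradicting (i).
\end{proof}

\subsection{Pesin charts}\label{subs:charts}
Let $\nu$ be an ergodic measure on $\Lambda$ which is not carried by a sink. Fix $\e>0$ such that $e^{3\e}\delta<1$, and put $Q=[-1,1]^2$, with coordinates $(u,v)$. We use the following standard facts of Pesin theory (see \cite{Ruelle}, \cite[\S 2]{LY}, \cite{KM}).

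There exist $\kappa\in(0,1)$, an invariant Borel set $X_\nu\subset\Lambda$ of full measure, a Borel function $\ell:X_\nu\to[1,\infty)$, and a Borel family of $C^1$ embeddings $\Phi_x:Q\to D$ with $\Phi_x(0)=x$, which have the properties below. Here $\sigma_x=\Phi_x(\set{0}\times[-1,1])$ is the \emph{local stable curve} of $x$.
\begin{enumerate}[(P1)]
\item $\Phi_x$ is $1$-Lipschitz, $\Phi_x^{-1}$ is $\ell(x)$-Lipschitz, and $\ell(f(x))\leq e^\e\ell(x)$.
\item $f(\Phi_x(0,v))=\Phi_{f(x)}(0,v')$ with $\abs{v'}\leq\kappa\abs{v}$.
\item A point of $\Phi_x(Q)$ whose image lies on $\sigma_{f(x)}$ belongs to $\sigma_x$.
\item $W^s(x)$ is the increasing union of the arcs $f^{-n}(\sigma_{f^n(x)})$. If $y\in X_\nu$ and $\sigma_y$ meets $W^s(x)$, then $\sigma_y$ is contained in one of these arcs.
\end{enumerate}
These are the usual Lyapunov charts, after straightening the local stable manifold and rescaling the domain to $Q$. The case $\chi^+=0$ is allowed. We take $X_\nu$ to consist of generic points of $\nu$, so that stable manifolds attached to different measures are disjoint. The two \emph{sides} of $\sigma_x$ are given by the sign of $u$, and the words \emph{horizontal} and \emph{height} refer to the chart.

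We call $\nu$ \emph{aperiodic} if it is not carried by a periodic orbit, that is, if it has no atoms.

\begin{lem}\label{lem:asymptotic}
If $\nu$ is aperiodic, then for every $z$ the set of points $x$ such that $\abs{f^n(x)-f^n(z)}\to0$ has measure zero.
\end{lem}

\begin{proof}
Call this set $A$. By Poincar\'e recurrence for $f\times f$, almost every pair in $A\times A$ lies on the diagonal. The diagonal has measure zero since $\nu$ has no atoms.
\end{proof}

\subsection{Separatrices}
We order a separatrix $\Gamma$ of $x$ starting from $x$, and write $\Gamma[y,z]$ and $\Gamma[y,\infty)$ for its intervals. Its \emph{limit set} is
$$L(\Gamma)=\bigcap_{y\in\Gamma}\overline{\Gamma[y,\infty)}.$$
If $\Gamma$ is bounded, $L(\Gamma)$ is a non-empty continuum and $\overline\Gamma=\set{x}\cup\Gamma\cup L(\Gamma)$.

Let $\Theta$ be the set of pairs $\theta=(x,\xi)$, where $x\in X_\nu$ and $\xi$ is a unit vector tangent to $\sigma_x$ at $x$. Each $\theta$ determines a separatrix $\Gamma_\theta$. If $T$ denotes the action of $f$ on unit tangent vectors, then $f(\Gamma_\theta)=\Gamma_{T\theta}$. Giving equal weights to the two points above $x$, we lift $\nu$ to a $T$-invariant measure. Poincar\'e recurrence for this measure gives:

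\begin{lem}\label{lem:recurrence}
Let $B\subset\R^2$ be closed. For almost every $\theta$ such that $\Gamma_\theta\subset B$, we have $f^{-n}(\Gamma_\theta)\subset B$ for infinitely many $n\geq0$.
\end{lem}

\section{Thin channels}\label{sec:channels}

\subsection{Local stable curves are barriers}
We keep the notation of \S\ref{subs:charts}. Given $\ell_0\geq1$, put $\eta=(1-\kappa)/2$, choose $a>0$ such that $aMe^\e\ell_0^3<\eta^2$, and set
$$\ell_k=e^{\e k}\ell_0,\qquad d_k=a\delta^k\ell_k^2/\eta .$$
Since $e^{3\e}\delta<1$,
\begin{equation}\label{eq:constants}
M\ell_{k+1}d_k<\eta\quad\text{for all }k\geq0.
\end{equation}
In particular $d_k<1$ and $d_k\to0$. By Lemma~\ref{lem:fill}(ii) we can choose $r=r(\ell_0)>0$ such that
\begin{equation}\label{eq:r}
2\ell_0r\leq d_0\quad\text{and}\quad\area(\Fill(\Lambda_{2\ell_0r}))\leq a.
\end{equation}
If $\ell(x)\leq\ell_0$, then $B(x,r)\subset\Phi_x(Q)$ by (P1).

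\begin{prop}\label{prop:barrier}
Let $x\in X_\nu$ with $\ell(x)\leq\ell_0$. Let $Y\subset\Lambda$ be a continuum containing two points of $B(x,r)$ on opposite sides of $\sigma_x$. Then
$$\dist(f^k(x),f^k(Y))\underset{k\to\infty}{\longrightarrow}0.$$
\end{prop}

\begin{proof}
This is clear if $Y$ meets $W^s(x)$, so assume that it does not. Write $x_k=f^k(x)$, $Y_k=f^k(Y)$, $\Phi_k=\Phi_{x_k}$ and $\sigma_k=\sigma_{x_k}$. Then $Y_k\cap\sigma_k=\emptyset$. We construct inductively arcs $\gamma_k\subset\Phi_k(Q)$, which are straight segments in the chart, such that:
\begin{enumerate}[(a)]
\item the endpoints of $\gamma_k$ belong to $Y_k$ and lie on opposite sides of $\sigma_k$;
\item $\gamma_k$ has diameter at most $d_k$;
\item $\area(\Fill(Y_k\cup\gamma_k))\leq a\delta^k$.
\end{enumerate}
By \eqref{eq:r}, the segment joining the two given points is a suitable $\gamma_0$.

Assume that $\gamma_k$ has been constructed. By (P2) and (P3), $f(\gamma_k)$ meets $\sigma_{k+1}$ exactly once, transversally, at a height in $[-\kappa,\kappa]$. By \eqref{eq:constants} its diameter is less than $\eta/\ell_{k+1}$, so (P1) gives
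\begin{equation}\label{eq:gate}
f(\gamma_k)\subset\Phi_{k+1}\big([-\eta,\eta]\times[-1+\eta,1-\eta]\big).
\end{equation}
Let $E=Y_{k+1}\cup f(\gamma_k)$. Let $\sigma^+$ and $\sigma^-$ be the parts of $\sigma_{k+1}$ with heights in $(1-\eta,1)$ and $(-1,-1+\eta)$. They are disjoint from $E$.

We claim that they lie in different components of $\R^2\setminus E$. Otherwise we could close up $\sigma_{k+1}$ into a loop by a path avoiding $E$. This loop would be disjoint from the continuum $Y_{k+1}$. So we could close up $f(\gamma_k)$ by a path which stays near $Y_{k+1}$ and avoids the first loop. We would obtain two loops in the plane meeting exactly once, transversally, which is impossible.

Hence one of these arcs, say $\sigma^+$, lies in a bounded component $V$ of $\R^2\setminus E$. By (c) and \eqref{eq:fill},
$$\area(V)\leq\area(\Fill(E))\leq a\delta^{k+1}.$$
So the area of $\Phi_{k+1}^{-1}(V)$ is at most $\eta d_{k+1}$. By Fubini's theorem, there is a height $v\in(1-\eta,1)$ at which the horizontal slice of this set has length at most $d_{k+1}<1$. Let $\gamma_{k+1}$ be the image under $\Phi_{k+1}$ of the closure of the component of $(0,v)$ in this slice.

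The endpoints of $\gamma_{k+1}$ belong to $\partial V\subset E$. By \eqref{eq:gate} they are not on $f(\gamma_k)$, so they belong to $Y_{k+1}$. This gives (a) and (b). Finally $Y_{k+1}\cup\gamma_{k+1}\subset\Fill(E)$, which gives (c) and completes the induction.

It follows that $\dist(Y_k,\sigma_k)\leq d_k$. Applying $f^j$ and using (P1) and (P2), we get
$$\dist(Y_{k+j},x_{k+j})\leq M^jd_k+\kappa^j.$$
We conclude by letting $k\to\infty$ and then $j\to\infty$.
\end{proof}

\subsection{Invariant separatrices do not return}
The same argument applies when the stable curve is one of the walls of the channel.

\begin{prop}\label{prop:noreturn}
Let $p$ be a fixed point and $\Gamma\subset\Lambda$ a separatrix of $p$ with $f(\Gamma)=\Gamma$. Then $\Gamma\cap L(\Gamma)=\emptyset$.
\end{prop}

\begin{proof}
We use the above constants for the Dirac mass at $p$, with $\ell_0=\ell(p)$. We may assume that $\Gamma$ begins with the upper half of $\sigma=\sigma_p$. Say that $y\in\Gamma\setminus\sigma$ is a \emph{return of order $k$} if there is a horizontal segment $\gamma$ of diameter at most $d_k$, joining $y$ to a point $w\in\Gamma\cap\sigma$, such that $\Gamma[w,y]\cup\gamma$ is a Jordan curve enclosing an area at most $a\delta^k$.

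Assume that $\Gamma$ meets $L(\Gamma)$. By invariance it does so at a point of $\sigma$ with height in $(0,\kappa)$. So there are arbitrarily short horizontal segments joining a point $y\in\Gamma\setminus\sigma$ to a point $w\in\Gamma\cap\sigma$. Near $w$ the compact arc $\Gamma[w,y]$ is vertical. Starting from $w$, we can therefore stop the segment at the first other point $y_0$ where it meets this arc. By Lemma~\ref{lem:fill}(ii), $y_0$ is a return of order $0$ if the segment is short enough.

Let now $y_k$ be a return of order $k$, with segment $\gamma_k$ and Jordan curve $C_k$. As before, $f(\gamma_k)$ satisfies \eqref{eq:gate}. By (P3), $f(y_k)\notin\sigma$, so $f(C_k)$ contains the arc $\sigma^+\subset\sigma$ of heights in $(1-\eta,1)$. The Jordan domain $V$ bounded by $f(C_k)$ has area at most $a\delta^{k+1}$, and it is adjacent to $\sigma^+$ on one side.

By Fubini's theorem, $V$ has a horizontal crosscut of diameter at most $d_{k+1}$ issued from a point of $\sigma^+$. Its other endpoint $y_{k+1}$ is neither on $\sigma$ nor on $f(\gamma_k)$. So $y_{k+1}\in\Gamma$, and $y_{k+1}\leq f(y_k)$ for the order of $\Gamma$. The corresponding Jordan curve is contained in $\overline V$, hence $y_{k+1}$ is a return of order $k+1$.

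We obtain points $y_k\notin\sigma$ with $y_k\leq f^k(y_0)$ for all $k$. This is absurd, since $f^k(y_0)\in\sigma$ for large $k$.
\end{proof}

\section{Aperiodic measures}\label{sec:aperiodic}

In this section we prove the first part of Theorem~\ref{thm:smooth}.

\subsection{Boxes}
Let $\nu$ be an aperiodic ergodic measure on $\Lambda$.

\begin{defi}
A \emph{box} is an open square $B$, together with a compact set $P\subset B\cap X_\nu$ on which $\ell$ is bounded by some $\ell_0$, such that:
\begin{itemize}
\item $B$ has diameter less than $r(\ell_0)$;
\item for $x\in P$, $\sigma_x\cap B$ is a graph joining the bottom of $B$ to its top, and this graph depends continuously on $x$.
\end{itemize}
\end{defi}

Countably many such sets $P$ cover a set of full measure. Indeed, by Lusin's theorem it is enough to cover a compact set on which $\ell$ is bounded and $x\mapsto\Phi_x$ is continuous for the $C^1$ topology. Around any point of such a set, take a small square $B$ with a side parallel to the stable direction, and let $P$ be the part of the set lying in a much smaller concentric closed square.

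By (P4), two of the graphs in a box are disjoint or equal. They are thus ordered from left to right by the abscissa $t(x)$ of their intersection with the horizontal median of $B$. By compactness, $\sigma_x\cap B$ depends continuously on $t(x)$. By Lemma~\ref{lem:asymptotic}, the measure $t_*(\nu|_P)$ has no atoms. Proposition~\ref{prop:barrier} applies to any $x\in P$ and any continuum in $\Lambda$ meeting both components of $B\setminus\sigma_x$.

\subsection{Limit sets avoid typical points}

\begin{prop}\label{prop:avoid}
Let $\nu$ be an aperiodic ergodic measure on $\Lambda$. There is a set of full $\nu$-measure which is disjoint from $L(\Gamma)$ for every separatrix $\Gamma\subset\Lambda$ of a point of $X_{\nu'}$, where $\nu'$ is any ergodic measure on $\Lambda$ not carried by a sink.
\end{prop}

\begin{proof}
Fix a box $(B,P)$ for $\nu$. Since $t_*(\nu|_P)$ has no atoms, for almost every $z\in P$ it gives positive mass to both $(t(z)-s,t(z))$ and $(t(z),t(z)+s)$, for all $s>0$. Assume that such a point $z$ belongs to $L(\Gamma)$, where $\Gamma\subset\Lambda$ is a separatrix of $x_0$.

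There are points $y_n\in\Gamma$ converging to $z$ and tending to infinity for the order of $\Gamma$. By (P4), only finitely many of them lie on $\sigma_z$. Fix $y=y_n\in B\setminus\sigma_z$, say to the right of $\sigma_z$. The set of $x\in P$ such that $\sigma_x$ has $z$ on its left and $y$ on its right has positive measure.

For any such $x$, the point $y_m$ is to the left of $\sigma_x$ when $m$ is large. So Proposition~\ref{prop:barrier} applies to the arc $Y=\Gamma[y,y_m]$. Since the iterates of $Y$ approach those of $x_0$ uniformly, we get $\abs{f^k(x)-f^k(x_0)}\to0$. This contradicts Lemma~\ref{lem:asymptotic}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:smooth}(1)}
Assume that the conclusion fails for some aperiodic $\nu$. Then the invariant Borel set $\Theta_\Lambda=\set{\theta\in\Theta,\ \Gamma_\theta\subset\Lambda}$ has positive measure. So it carries an ergodic $T$-invariant probability measure $\tilde\nu$ which projects to $\nu$. The compact sets $L_\theta=L(\Gamma_\theta)$ depend measurably on $\theta\in\Theta_\Lambda$ and satisfy $f(L_\theta)=L_{T\theta}$.

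\begin{lem}\label{lem:common}
There is a periodic point $q$ such that $\Theta_q=\set{\theta\in\Theta_\Lambda,\ q\in L_\theta}$ has positive $\tilde\nu$-measure.
\end{lem}

\begin{proof}
Let $\mathcal L=\set{(\theta,z),\ \theta\in\Theta_\Lambda,\ z\in L_\theta}$. We first show by the Krylov--Bogolyubov argument that $\mathcal L$ carries a $(T\times f)$-invariant measure with first marginal $\tilde\nu$. Lift $\tilde\nu$ to $\mathcal L$ by a measurable section, average the first $n$ iterates of this lift, and take a cluster value in the compact space $(\Lambda\times S^1)\times\Lambda$. This cluster value is invariant, and all the measures involved have first marginal $\tilde\nu$. By Lusin's theorem there are compact subsets of $\Theta_\Lambda$, of measure arbitrarily close to $1$, above which $\mathcal L$ is closed. So the cluster value is carried by $\mathcal L$.

Passing to an ergodic component, we get such a measure whose second marginal $m$ is ergodic for $f$. Then $m$-almost every point belongs to some $L_\theta$. By Proposition~\ref{prop:avoid}, $m$ cannot be aperiodic. So it is carried by a periodic orbit, and the lemma follows.
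\end{proof}

Consider the product measure $\tilde\nu\times\nu\times\tilde\nu$ and the function
$$\rho(\theta_1,x,\theta_2)=\dist\big(x,\ \overline{\Gamma_{\theta_1}}\cup\overline{\Gamma_{\theta_2}}\big).$$
By Lemma~\ref{lem:asymptotic} and Proposition~\ref{prop:avoid}, $\nu(\overline{\Gamma_\theta})=0$ for every $\theta\in\Theta_\Lambda$. So $\rho>0$ almost everywhere. By Poincar\'e recurrence, the set of triples along whose forward orbit $\rho$ tends to $0$ has measure zero.

Now choose a box $(B,P)$ such that the part of $\Theta_q$ lying above $P$ has positive measure. Denote by $x_i$ the base point of $\theta_i$. Since $t_*(\nu|_P)$ has no atoms, the triples such that
$$\theta_1,\theta_2\in\Theta_q,\qquad x_1,x,x_2\in P,\qquad t(x_1)<t(x)<t(x_2)$$
form a set of positive measure. For such a triple, $Y=\overline{\Gamma_{\theta_1}}\cup\overline{\Gamma_{\theta_2}}$ is a continuum in $\Lambda$, because both pieces contain $q$. It contains $x_1$ and $x_2$, which lie on opposite sides of $\sigma_x$. By Proposition~\ref{prop:barrier}, $\rho$ tends to $0$ along the orbit of the triple. This contradiction completes the proof. \qed

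\section{Periodic points}\label{sec:periodic}

In this section we prove the second part of Theorem~\ref{thm:smooth}. Let $\Gamma\subset\Lambda$ be a separatrix of a periodic point $p$. Let $g$ be an iterate of $f$ which preserves the orientation, fixes $p$, and maps $\Gamma$ onto itself. We put $Z=\overline\Gamma$ and $L=L(\Gamma)$.

The results of Section~\ref{sec:channels} apply to $g$ and the invariant set $Z$. Indeed, $Z$ is a non-separating continuum by Lemma~\ref{lem:fill}, so it has arbitrarily small closed disk neighborhoods, and $g$ contracts area on these.

\subsection{The prime end defined by the separatrix}

\begin{lem}\label{lem:free}
The set $\Gamma\cup\set{p}$ is disjoint from $L$.
\end{lem}

\begin{proof}
We know from Proposition~\ref{prop:noreturn} that $\Gamma\cap L=\emptyset$. If $p$ belonged to $L$, then $\Gamma$ would be a properly embedded line in the simply connected domain $S^2\setminus L$. Then $Z$ would separate the plane, which it does not.
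\end{proof}

Let $U=S^2\setminus Z$. We recall some facts from Carath\'eodory's theory (see \cite[Chap. 2]{Pom}). Adding the circle of prime ends compactifies $U$ into a closed disk, to which $g$ extends as a homeomorphism. A prime end $\pe$ is defined by a chain of crosscuts $c_n$ whose diameters tend to zero. The domains $U_n$ that they cut off determine a basis of neighborhoods of $\pe$. The limits in the plane of such chains are the \emph{principal points} of $\pe$, and they form a continuum. If there is only one principal point, then some path in $U$ converges both to $\pe$ and to this point.

By Lemma~\ref{lem:free}, near any point of $\Gamma$ the set $Z$ is reduced to a smooth arc. So the two sides of $\Gamma$ define two disjoint open arcs of prime ends, each naturally identified with $\Gamma$ and invariant under $g$. Let $A$ be one of them, and let $\pe$ be the endpoint of $A$ which corresponds to going to infinity along $\Gamma$. It is fixed by $g$, and $g$ moves the points of $A$ away from $\pe$.

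For any chain $(c_n)$ defining $\pe$ and for large $n$, one end of $c_n$ lies in $A$. It corresponds to a point $z_n\in\Gamma$, and $z_n$ tends to infinity for the order of $\Gamma$.

\begin{lem}\label{lem:principal}
The prime end $\pe$ has a unique principal point $q$. It is fixed by $g$ and belongs to $L$.
\end{lem}

\begin{proof}
Assume that a chain $(c_n)$ converges to a point which is not fixed. For large $n$, the crosscuts $c_n$ and $g(c_n)$ have disjoint closures. The domains $U_n$ and $g(U_n)$ intersect, since both are adjacent to $\pe$, and neither contains $\infty$. So they are nested. The end of $g(c_n)$ in $A$ is farther from $\pe$ than that of $c_n$, hence $U_n\subset g(U_n)$.

On the other hand $U_n\subset\Fill(Z\cup c_n)$, which for large $n$ lies in a disk where $g$ contracts area. This is a contradiction. So the principal points form a continuum of fixed points of $g$ in $\Lambda$, which must be a single point $q$. Finally $q=\lim z_n\in L$.
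\end{proof}

From now on we fix a chain $(c_n)$ converging to $q$, and a path $\alpha$ in $U$ converging to $\pe$ and to $q$.

\subsection{Local picture at the principal point}\label{subs:local}
By Lemma~\ref{lem:free}, $q\neq p$. The points $z_n$ tend to $q$ and their forward orbits converge to $p$, so $q$ is not a sink. Replacing $g$ by $g^2$, we may assume that its multipliers at $q$ satisfy $0<\mu<1\leq\lambda$.

Apply Proposition~\ref{prop:barrier} at $q$ to the compact subarcs of $\Gamma$. Since these arcs converge to $p$ under iteration, $\Gamma$ cannot have points close to $q$ on both sides of $\sigma_q$. It does not meet $\sigma_q$ either.

Near $q$ the map $g$ is topologically conjugate to a product $(u,v)\mapsto(h(u),v/2)$, where $h$ is its restriction to a local unstable or center manifold and $\sigma_q$ corresponds to $\set{u=0}$. This is the Hartman--Grobman theorem if $\lambda>1$, and the reduction principle \cite{PT} if $\lambda=1$. We may assume that $\Gamma$ lies on the side $u>0$. The fixed point of $h$ is isolated. It is not attracting on this side, since the $z_n$ are not attracted by $q$. So it is repelling on this side.

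We thus obtain topological coordinates $(u,v)\in[-2,2]^2$, centered at $q$, on a neighborhood which does not contain $p$, such that:
\begin{itemize}
\item on $[0,1]\times[-1,1]$, $g$ coincides with $F(u,v)=(2u,v/2)$;
\item $\Gamma$ does not meet $\set{u\leq0}$, and $Z$ does not meet $\set{u<0}$.
\end{itemize}

\subsection{Accesses and landing}

\begin{prop}\label{prop:landing}
For large $n$, the point $z_n$ lies on the axis $\set{v=0}$.
\end{prop}

Let us first explain how this finishes the proof of Theorem~\ref{thm:smooth}. Let $z=z_n$ with $n$ large, and let $\beta$ be the segment of the axis joining $z$ to $g^{-1}(z)$. Its backward orbit stays close to the orbit of $q$, and its endpoints are those of the arc $\Gamma[z,g^{-1}(z)]$. By Lemma~\ref{lem:fill}(iii) these two arcs coincide. Iterating backward, we see that $\Gamma[z,\infty)$ is the segment of the axis from $z$ to $q$. So $\Gamma$ is a connection.

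\begin{proof}[Proof of Proposition~\ref{prop:landing}]
Assume the contrary. Passing to a subchain and changing the sign of $v$ if needed, we may assume that all the $z_n$ belong to the open quadrant $S=(0,1)^2$.

\smallskip
\noindent\emph{Step 1: both sides of $S$ meet $Z$.}
Since $z_n\to q$, the forward orbits of the $z_n$ accumulate at a point $(u_0,0)$, and their backward orbits at a point $(0,v_0)$, with $u_0,v_0\in[1/2,1]$. Both points belong to $Z$. By Lemma~\ref{lem:fill}(iii), $Z$ contains $[0,u_0]\times\set{0}$. By invariance it contains the points $(0,2^{-k}v_0)$, $k\geq0$. Note that all points of $Z$ on the axis $\set{u=0}$ belong to $L$.

\smallskip
\noindent\emph{Step 2: paths issued from $\Gamma$ stay in $S$.}
We claim that $q$ has a neighborhood $N$ with the following property: any path in $N$ which starts at a point of $\Gamma\cap S$, and is otherwise contained in $U$, stays in $S$.

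Fix a path $\omega$ in the domain $S^2\setminus L$ joining $p$ to a point of $\set{u<0}$. Choose $k$ so large that $\omega$ avoids the segment $\set{0}\times[0,2^{-k}v_0]$. Let $N=\set{\abs{u}<u_0,\ \abs{v}<2^{-k}v_0}$.

If a path as above leaves $S$, by Step 1 it first does so at a point of an open interval $J$ of this segment which is disjoint from $Z$ and has its endpoints in $L$. This interval is a crosscut of the simply connected domain $S^2\setminus L$, so its two sides lie in different components of $S^2\setminus(L\cup J)$. However, its right side is joined to $p$ by the path followed by $\Gamma$, and its left side is joined to $p$ through $\set{u<0}$ and $\omega$. All of these avoid $L\cup J$. This contradiction proves the claim.

\smallskip
\noindent\emph{Step 3: a loop which does not wind around $\Gamma$.}
For large $n$, $c_n$ meets $\alpha$ at a point $w$ such that $c_n$ and the tail $\alpha_0$ of $\alpha$ starting at $w$ are contained in $N\cap\set{u<1/2}$. By Step 2, applied to the path which follows $c_n$ from $z_n$ to $w$ and then $\alpha_0$, we have $\alpha_0\subset S$. Hence $F(\alpha_0)=g(\alpha_0)\subset S$ as well.

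Both $\alpha_0$ and $F(\alpha_0)$ converge to $\pe$, so both meet $c_m$ for large $m$. By Step 2 again, the open arc $c_m$ lies in $S$. Following $\alpha_0$, then $c_m$, then $F(\alpha_0)$ backward, we get a compact path $\tau\subset S\cap U$ from $w$ to $F(w)$.

Let $C$ be the loop which goes from $q$ to $w$ along $\alpha_0$, follows $\tau$, and returns to $q$ along $F(\alpha_0)$. It is contained in $[0,1]^2$ and avoids the connected set $\Gamma\cup\set{p}$. Since $p$ is outside the coordinate neighborhood, $C$ has winding number zero around every point of $\Gamma$.

\smallskip
\noindent\emph{Step 4: conclusion.}
We now regard $F$ as a linear map of the whole $(u,v)$-plane. It preserves the function $uv$, which has a positive minimum on $\tau$. Fix $z=z_j=(u_1,v_1)$, with $j$ so large that $u_1v_1$ is less than this minimum.

For every $k\in\Z$, the loop $C$ avoids $F^k(z)$ and has winding number zero around it. Indeed, if $F^k(z)\in[0,1]^2$, then the orbit segment from $z$ to $F^k(z)$ stays in this square, so $F^k(z)=g^k(z)\in\Gamma$. Otherwise $F^k(z)$ is outside a square containing $C$. Equivalently, every loop $F^k(C)$ has winding number zero around $z$.

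The same then holds for the sum of the loops $F^k(C)$, $-n\leq k<n$. After cancellation, this sum consists of $F^{-n}(\alpha_0)$ run backward, the concatenation $\tau_n$ of the paths $F^k(\tau)$, and $F^n(\alpha_0)$. We compute its winding number by counting crossings with the ray $R=\set{sz,\ s\geq1}$.

For large $n$, $F^{-n}(\alpha_0)\subset\set{u<u_1}$ and $F^n(\alpha_0)\subset\set{v<v_1}$, so these two paths miss $R$. The path $\tau_n$ lies in the region $\set{u>0,\ uv>u_1v_1}$, which $R$ divides into two parts. It starts in one part and ends in the other. So the winding number is $\pm1$, a contradiction.
\end{proof}

\section{Polynomial automorphisms}\label{sec:polynomial}

Let $f$ be as in the Main Theorem. We also view it as an automorphism of $\C^2$. By the work of Friedland and Milnor \cite{FM} it has the following properties:
\begin{itemize}
\item every forward or backward orbit is either bounded or tends to infinity;
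\item the set $K_\C$ of points of $\C^2$ whose full orbit is bounded is compact;
\item every iterate of $f$ has finitely many fixed points in $\C^2$.
\end{itemize}
We put $K=K_\C\cap\R^2$. Every invariant probability measure on $\R^2$ is carried by $K$.

\begin{prop}\label{prop:ushiki}
The map $f$ has no connection.
\end{prop}

\begin{proof}
Let $\Gamma$ be a separatrix of $p$ which is a connection ending at $q$. Passing to an iterate, we assume that $p$ and $q$ are fixed, with positive multipliers.

The complex (strong) stable manifold of $p$ is the image of an injective holomorphic immersion $\psi^s:\C\to\C^2$, which maps a real half-line onto $\Gamma$. There is also an injective holomorphic immersion $\psi^u:\C\to\C^2$, which maps a real interval onto an arc of $\Gamma$, and whose image consists of points converging to $q$ under backward iteration. If $q$ is a saddle, $\psi^u$ parameterizes its complex unstable manifold. If $q$ has a multiplier equal to $1$, it is provided by Lemma~\ref{lem:parabolic}.

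Let $O\subset\C$ be the set of points near which $\psi^s=\psi^u\circ\varphi$ for some holomorphic function $\varphi$. This set is open. It is non-empty because the two curves share an arc. Since $\psi^u$ is injective, $\varphi$ is well defined on $O$.

We claim that $\abs{\varphi}$ tends to infinity at every point $\zeta\in\partial O$. Otherwise there are $\zeta_n\in O$ converging to $\zeta$ such that $\varphi(\zeta_n)$ converges to some $w$. The germs of curves defined by $\psi^s$ at $\zeta$ and by $\psi^u$ at $w$ then have a non-isolated intersection. So they coincide and $\zeta\in O$, which is absurd.

Assume that $O$ is not dense, and take a small disk centered at a boundary point of $\overline O$. On this disk the function equal to $1/\varphi$ on $O$ and to $0$ elsewhere is continuous, and it is holomorphic outside its zero set. By Rad\'o's theorem it is holomorphic. This is impossible, since it vanishes on an open set but not identically.

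So $O$ is dense. Since $\psi^s(O)\subset K_\C$, the map $\psi^s$ is bounded, contradicting Liouville's theorem.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\nu$ be an ergodic measure which is not carried by a sink, and assume that the points with a bounded separatrix have positive measure. Then for some closed ball $B$, the set of $\theta$ such that $\Gamma_\theta\subset B$ has positive measure. By Lemma~\ref{lem:recurrence}, for almost every such $\theta$ no backward orbit issued from $\Gamma_\theta$ tends to infinity. So these backward orbits are bounded. The forward orbits are bounded too, hence $\Gamma_\theta\subset K$.

Apply Theorem~\ref{thm:smooth} with $\Lambda=K$ and $D$ a large disk. By its first part $\nu$ is carried by a periodic orbit, and by its second part $\Gamma_\theta$ is a connection. This contradicts Proposition~\ref{prop:ushiki}.
\end{proof}

\section{Complements}\label{sec:complements}

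\subsection{Embeddings of the disk}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Extend the embedding $f:D\to D$ to a diffeomorphism of the plane, and let $\Lambda=\bigcap_{n\geq0}f^n(D)$. A separatrix which does not reach $\partial D$ is contained in $D$. By Lemma~\ref{lem:recurrence}, almost every such separatrix is contained in $\Lambda$. If $f$ is Kupka--Smale, its iterates have finitely many fixed points in $\Lambda$ and there is no connection. The conclusion follows from Theorem~\ref{thm:smooth} and the Kupka--Smale theorem.
\end{proof}

\subsection{Closing lemma and boundary of zero entropy}
We use the following results, which hold for a mildly dissipative smooth embedding of the closed disk into its interior.
\begin{enumerate}[(A)]
\item Every invariant probability measure is supported in the closure of the periodic points \cite{CP}.
\item If the entropy vanishes, then either the map is infinitely renormalizable, or its periods are bounded and every forward orbit converges to a periodic orbit \cite{CPT}.
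\item If the entropy vanishes and the map is a limit of embeddings with positive entropy, then it is infinitely renormalizable \cite{CPT}.
\end{enumerate}
A H\'enon map need not have a trapping disk containing $K$, so we first modify it away from $K$.

\begin{proof}[Proof of Corollary~\ref{cor:henon}]
Choose $R$ such that $K\subset(-R,R)^2$ and $m:=R^2+c>2R+2$. Let $P$ be a smooth function which equals $x^2+c$ for $\abs{x}\leq R$, is at least $m$ for $\abs{x}\geq R$, and equals $m+1$ for $\abs{x}\geq R+1$. Let $h$ be a smooth function which equals $by$ for $\abs{y}\leq R$ and satisfies $0<\abs{h'}\leq\abs{b}$ and $\sup\abs{h}<R$. Put
$$\tilde f(x,y)=(P(x)-h(y),\ x).$$
This is an area contracting embedding of the plane, equal to $f$ on $[-R,R]^2$. Its first coordinate is bounded by some $A\geq R$. Let $D$ be a smooth disk contained in $\set{\abs{x}\leq A+1}$, whose interior contains $[-A,A]\times[-A-1,A+1]$. Then $\tilde f$ maps $D$ into its interior.

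Write an orbit of $\tilde f$ as $(x_n,x_{n-1})$. If $\abs{x_n}\geq R$, then $x_{n+1}>R+1$. From then on $x_{k+1}=m+1-h(x_{k-1})$, so the orbit converges to a fixed sink $s$, independent of the orbit. Consequently the maximal invariant set of $\tilde f$ in $D$ is the union of $K$ and a subset of the basin of $s$. The ergodic measures of $\tilde f$ are those of $f$ together with the Dirac mass at $s$, and the two maps have the same entropy.

By Lemma~\ref{lem:recurrence}, almost every separatrix of $\tilde f$ which does not reach $\partial D$ lies in the maximal invariant set. It is disjoint from the basin of $s$, so it lies in $K$ and is a bounded separatrix of $f$. By the Main Theorem, $\tilde f$ is therefore mildly dissipative on $D$.

We now apply (A), (B) and (C) to $\tilde f$. A periodic disk $\Delta$ of period greater than $1$ cannot meet the basin of $s$. So the orbit of $\tilde f(\Delta)$ stays in $(-R,R)^2$, and $f$ is infinitely renormalizable whenever $\tilde f$ is. This gives (1) and (2). For (3), note that if $(c',b')$ is close to $(c,b)$, the same construction applies to $f_{c',b'}$ with $P+c'-c$ and $(b'/b)h$. The resulting embeddings converge smoothly to $\tilde f$.
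\end{proof}

\subsection{Concluding remarks}
The condition $\abs{\jac f}<1$ cannot be relaxed. For an area preserving H\'enon map, the separatrices of a saddle enclosed by an invariant circle are bounded.

Our arguments depend on the topology of the real plane. When $\abs{\jac f}<1/d^2$, Wiman's theorem gives more, namely that the components of $K_\C$ in complex stable manifolds are bounded for the leafwise topology. We do not obtain this for larger Jacobians. In particular our method does not address the question in \cite[\S 4]{DL} on the total disconnectedness of complex stable slices.

\appendix
\section{The repelling curve of a semi-parabolic point}\label{app:parabolic}

The following is classical for fixed points of multiplicity two \cite{Ueda}. We include a proof which covers any multiplicity.

\begin{lem}\label{lem:parabolic}
Let $f$ be as in the Main Theorem. Let $\Gamma$ be a connection ending at a fixed point $q$ with multipliers $1$ and $\mu\in(0,1)$. Then there is an injective holomorphic immersion $\psi:\C\to\C^2$ such that $f^{-n}(\psi(\zeta))\to q$ for all $\zeta$, and which maps a real half-line onto a terminal interval of $\Gamma$.
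\end{lem}

\begin{proof}
By the Poincar\'e--Dulac theorem, for every $N$ there are holomorphic coordinates at $q$, real on $\R^2$, in which
$$f^{-1}(x,y)=\big(P_1(x),\ yP_2(x)\big)+O\big(\Vert(x,y)\Vert^N\big),$$
where $P_1$ and $P_2$ are real polynomials with $P_1'(0)=1$ and $P_2(0)=1/\mu$. Since $q$ is an isolated fixed point in $\C^2$, there is $k\geq1$ such that for large $N$, $P_1(x)=x+cx^{k+1}+\cdots$ with $c\neq0$. We take $N\geq4k+2$. The curve $\Gamma$ is tangent at $q$ to the $x$-axis, say on the side $x>0$. Its points converge to $q$ under $f^{-1}$, so $c<0$.

Let $w$ be a real Fatou coordinate of $P_1$ on the attracting petal containing the small positive reals. Its inverse $x(w)$ is defined and univalent on a right half-plane, with $\abs{x(w)}\asymp\abs{w}^{-1/k}$ and $\abs{x'(w)}\asymp\abs{w}^{-1-1/k}$. We look for a solution of $f^{-1}(\psi(\zeta))=\psi(\zeta+1)$ on $\set{\operatorname{Re}\zeta>R}$ of the form
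$$\psi(\zeta)=\big(x(\zeta+\xi_1(\zeta)),\ \zeta^{-2}\xi_2(\zeta)\big).$$
With $\xi=(\xi_1,\xi_2)$, the equation reads
$$\xi_1(\zeta+1)=\xi_1(\zeta)+A_1(\zeta,\xi(\zeta)),\qquad \xi_2(\zeta+1)=\mu^{-1}\xi_2(\zeta)+A_2(\zeta,\xi(\zeta)).$$
Here $A_1=O(\abs{\zeta}^{-2})$ and $A_2=O(\abs{\zeta}^{-1/k})$ are holomorphic, and the bounds are uniform for $\abs{\xi_1},\abs{\xi_2}\leq2$. By the Cauchy estimates, their derivatives with respect to $\xi$ satisfy the same bounds for $\abs{\xi_1},\abs{\xi_2}\leq1$. So for large $R$ the operator
$$\xi\longmapsto\Big(-\sum_{j\geq0}A_1(\zeta+j,\xi(\zeta+j)),\ -\sum_{j\geq0}\mu^{j+1}A_2(\zeta+j,\xi(\zeta+j))\Big)$$
is a contraction of the unit ball of the space of pairs of bounded holomorphic functions on the half-plane. Its fixed point solves the equation and is real on the real axis.

On $\set{\operatorname{Re}\zeta>R+2}$ we have $\abs{\xi_1'}\leq1/2$, so $\psi$ is an injective immersion there. The formula $\psi(\zeta)=f^n(\psi(\zeta+n))$ extends it to an injective immersion of $\C$, and $f^{-n}(\psi(\zeta))=\psi(\zeta+n)\to q$.

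For large real $\zeta$, the point $\psi(\zeta)$ is real, lies on the same side of $\sigma_q$ as $\Gamma$, and its backward orbit stays close to $q$. In the product model of \S\ref{subs:local}, such points lie on the half-axis $\set{u>0,\ v=0}$, which is the terminal part of $\Gamma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} K. T. Alligood and J. A. Yorke, \emph{Accessible saddles on fractal basin boundaries}, Ergodic Theory Dynam. Systems 12 (1992), 377--400.

\bibitem{BC} M. Benedicks and L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.

\bibitem{CL} M. L. Cartwright and J. E. Littlewood, \emph{Some fixed point theorems}, Ann. of Math. 54 (1951), 1--37.

\bibitem{CLM} A. de Carvalho, M. Lyubich and M. Martens, \emph{Renormalization in the H\'enon family, I: universality but non-rigidity}, J. Stat. Phys. 121 (2005), 611--669.

\bibitem{CP} S. Crovisier and E. Pujals, \emph{Strongly dissipative surface diffeomorphisms}, Comment. Math. Helv. 93 (2018), 377--400.

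\bibitem{CPT} S. Crovisier, E. Pujals and C. Tresser, \emph{Mildly dissipative diffeomorphisms of the disk with zero entropy}, Acta Math. 232 (2024), 221--323.

\bibitem{DL15} R. Dujardin and M. Lyubich, \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\C^2$}, Invent. Math. 200 (2015), 439--511.

\bibitem{DL} R. Dujardin and M. Lyubich, \emph{Structure of hyperbolic polynomial automorphisms of $\C^2$ with disconnected Julia sets}, arXiv:2309.14135.

\bibitem{FM} S. Friedland and J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem{KM} A. Katok and L. Mendoza, \emph{Dynamical systems with nonuniformly hyperbolic behavior}, supplement to A. Katok and B. Hasselblatt, Introduction to the modern theory of dynamical systems, Cambridge Univ. Press, 1995.

\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, I}, Ann. of Math. 122 (1985), 509--539.

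\bibitem{LP} M. Lyubich and H. Peters, \emph{Classification of invariant Fatou components for dissipative H\'enon maps}, Geom. Funct. Anal. 24 (2014), 887--915.

\bibitem{Mather} J. Mather, \emph{Invariant subsets for area preserving homeomorphisms of surfaces}, in Mathematical analysis and applications, Part B, Academic Press, 1981, 531--562.

\bibitem{PT} J. Palis and F. Takens, \emph{Topological equivalence of normally hyperbolic dynamical systems}, Topology 16 (1977), 335--345.

\bibitem{Pixton} D. Pixton, \emph{Planar homoclinic points}, J. Differential Equations 44 (1982), 365--382.

\bibitem{Pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Ruelle} D. Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES 50 (1979), 27--58.

\bibitem{Ueda} T. Ueda, \emph{Local structure of analytic transformations of two complex variables, II}, J. Math. Kyoto Univ. 31 (1991), 695--711.

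\bibitem{Ushiki} S. Ushiki, \emph{Sur les liaisons-cols des syst\`emes dynamiques analytiques}, C. R. Acad. Sci. Paris S\'er. A-B 291 (1980), A447--A449.

\bibitem{list} J. X\'enelkis de H\'enon, \emph{H\'enon maps: a list of open problems}, Arnold Math. J. (2024), arXiv:2312.03907. Section 3 by S. Crovisier and E. Pujals.

\end{thebibliography}

\end{document}
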